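\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\mpj}{\textnormal{\textsc{mpj}}}
\newcommand{\mpjh}{\widehat{\mpj}}
\newcommand{\plr}{\textnormal{\textsc{plr}}}
\newcommand{\bits}{\{0,1\}}

\title{An Elementary Sublinear Protocol for Multi-Party Pointer Jumping
and a Polynomial Improvement}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Brody and Chakrabarti proved that $k$-layer pointer jumping, with $n$
vertices per layer, has a deterministic one-way number-on-the-forehead
protocol of cost $O(n(k\log\log n/\log n)^{(k-2)/(k-1)})$ for every
$k\ge3$. Their proof, like the later one of Brody and Sanchez,
ultimately rests on colouring random graphs. We give a short,
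self-contained proof by an explicit protocol whose analysis is direct
counting. The protocol costs only $O(n/2^{\sqrt{\log n}/4})$ bits.

Changing one ingredient of the protocol lowers its cost to
$O(n^{0.99})$. To our knowledge, the best previous bound was
$O(n\log\log n/\log n)$.
\end{abstract}

\section{Introduction}

In the \emph{number-on-the-forehead} (NOF) model of Chandra, Furst and
Lipton~\cite{CFL83}, players $\plr_1,\ldots,\plr_k$ evaluate a function
of $k$ arguments, and $\plr_j$ sees every argument but the $j$th. Strong
enough lower bounds in this model would imply lower bounds for
$\mathsf{ACC}^0$ circuits~\cite{BT94}. Pointer jumping is a standard
candidate for such bounds, so it is useful to understand why it admits
nontrivial protocols at all.

All our protocols are deterministic and \emph{one-way}. The players write
one message each, possibly empty, on a shared blackboard in the order
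$\plr_1,\ldots,\plr_k$, and the last message is the answer. We write
$C(F)$ for the least worst-case total number of bits written by such a
protocol for $F$. Logarithms are binary.

\subsection{The Pointer Jumping Problem and Previous Results}

An input to the Boolean problem $\mpj_k$ consists of an index $i\in[n]$,
functions $f_2,\ldots,f_{k-1}:[n]\to[n]$ and a string $x\in\bits^n$.
Viewing $x$ as a function on $[n]$, we set
\[
  \mpj_k(i,f_2,\ldots,f_{k-1},x) ~:=~ x\circ f_{k-1}\circ\cdots\circ f_2(i)\,.
\]
In the non-Boolean problem $\mpjh_k$, a further function $f_k:[n]\to[n]$
takes the place of $x$.

Wigderson proved that $C(\mpj_3)=\Omega(\sqrt n)$ (see~\cite{BHK01}), and
Viola and Wigderson~\cite{VW07} obtained $\Omega(n^{1/(k-1)})$ for each
constant $k$. In the other direction, Pudl\'ak, R\"odl and
Sgall~\cite{PRS97} solved $\mpj_3$ with $O(n\log\log n/\log n)$ bits under
the promise that $f_2$ is a permutation. The first sublinear bound without
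a promise is the main theorem of Brody and Chakrabarti.

\begin{thm}[\cite{BC08}]\label{thm:bc}
For all $k\ge3$,
\[
  C(\mpj_k) ~=~ O\left(n\left(\frac{k\log\log n}{\log n}\right)^{(k-2)/(k-1)}\right).
\]
\end{thm}

Their proof calls the protocol of~\cite{PRS97}, whose existence is shown
by bounding the chromatic number of a random graph. It then covers
arbitrary functions by small families of permutations and inducts over the
layers. Brody and Sanchez~\cite{BS15} later proved the stronger bound
$C(\mpj_3)=O(n\log\log n/\log n)$. They avoid the covering step, but need
a martingale analysis of cliques in random graphs with dependent edges.
For the non-Boolean problem, the known bounds are $O(n\log\log n)$ when
$k=3$~\cite{DJS98} and $O(n(\log\log n)^2/\log n)$ when
$k\ge4$~\cite{BS15}.

\subsection{Our Results}

We obtain Theorem~\ref{thm:bc}, for all $k$ at once, from the following
stronger statement. Its proof uses no probability, no induction and no
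outside result, and it treats permutations and other functions alike.

\begin{thm}\label{thm:simple}
For all $k\ge3$, we have $C(\mpj_k)=O\bigl(n/2^{\sqrt{\log n}/4}\bigr)$.
\end{thm}

A short additional argument saves a power of $n$.

\begin{thm}\label{thm:poly}
For all $k\ge3$, we have $C(\mpj_k)=O(n^{96/97})$ and
$C(\mpjh_k)=O(n^{0.99})$.
\end{thm}

The implied constants do not depend on $k$.

Several ingredients come from earlier work. Having $\plr_1$ send parities,
from which the last player cancels bits supplied by $\plr_2$, is the idea
of Pudl\'ak, R\"odl and Sgall~\cite{PRS97}. Sending heavily requested bits
in the clear appears in~\cite{BC08}. Our rule for forming the parities is
adapted from the coordinate-swapping construction of induced matchings by
Alon, Moitra and Sudakov~\cite[Section~2.2]{AMS12}. Broadcasting one parity
per induced matching is known from coded caching~\cite{MN14}; see in
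particular Shangguan, Zhang and Ge~\cite{SZG16} and Shanmugam, Tulino and
Dimakis~\cite{STD17}. Definition~\ref{def:scheme} below is a variant of the
placement delivery arrays~\cite{YCTC15} used in that area.

The step we believe to be new is Lemma~\ref{lem:protocol}, which applies
these objects to pointer jumping. It groups the vertices into blocks and
lets $\plr_1$ tell $\plr_2$ which pairs of blocks carry unusually many
pointers.

\subsection{Organization}

Section~\ref{sec:main} contains the whole proof of
Theorems~\ref{thm:bc} and~\ref{thm:simple}. Section~\ref{sec:poly} proves
Theorem~\ref{thm:poly} and is not needed for the other two.

\section{A Sublinear Upper Bound}\label{sec:main}

\subsection{Notation and Overall Plan}

We write an input to $\mpj_3$ as $(i,f,x)$, so the answer is $x_{f(i)}$.
Thus $\plr_1$ sees $(f,x)$, $\plr_2$ sees $(i,x)$ and $\plr_3$ sees
$(i,f)$.

Here is the idea. Cut $[n]$ into blocks, and let $Y_{a,b}$ list the bits
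of $x$ reached by the pointers going from block $a$ to block $b$. If $i$
is in block $a$ and $f(i)$ is in block $b$, then $\plr_3$ wants a bit of
$Y_{a,b}$. Suppose $\plr_2$ reveals $x$ on block $a$. Then $\plr_3$ can
work out $Y_{b,a}$, so $\plr_1$ need only send $Y_{a,b}\oplus Y_{b,a}$.
When the lists have similar lengths, this saves a factor of about $2$. By
naming blocks with words of length $d$ and swapping each position
separately, we can combine about $2^d$ lists in one sum. The rare lists
that are too long can be left to $\plr_2$.

\subsection{A 3-Player Protocol}

The following definition records which lists may be added together.

\begin{defn}\label{def:scheme}
Let $t\ge1$. An \emph{$(N,t)$-scheme} consists of a set $W$ of $N$ words,
a relation ``$a$ \emph{meets} $b$'' on $W$, and a \emph{tag} $\tau(a,b)$
for each $(a,b)\in W^2$, such that
\begin{itemize}
  \item[(i)] each word meets at most $N/t$ words;
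  \item[(ii)] there are at most $N^2/t^2$ different tags;
  \item[(iii)] if $(a,b)\ne(a',b')$ and $\tau(a,b)=\tau(a',b')$, then $a$
  meets $b'$.
\end{itemize}
\end{defn}

\begin{lem}\label{lem:scheme}
For each integer $d\ge2$, there is a $(2^{d^2},\,2^{d/2-1})$-scheme.
\end{lem}
\begin{proof}
Put $q=2^d$, $W=[q]^d$, $N=q^d$ and $t=2^{d/2-1}$. Say that $a$ meets $b$
if $a_s=b_s$ for some position $s$, and let
\[
  \tau(a,b) ~:=~ \bigl(\{a_1,b_1\},\ldots,\{a_d,b_d\}\bigr)\,.
\]
A word meets at most $dN/q\le N/t$ words, which is~(i). The number of tags
is
\[
  \left(\frac{q(q+1)}{2}\right)^{d}
  ~=~ \frac{N^2}{2^d}\left(1+\frac1q\right)^{d}
  ~\le~ \frac{eN^2}{2^d} ~\le~ \frac{N^2}{t^2}\,,
\]
which is~(ii). For~(iii), note that $\tau(a,b)$ and $b$ together determine
$a$. Distinct pairs $(a,b)$ and $(a',b')$ with the same tag therefore have
$b'_s\ne b_s$ for some $s$. As $b'_s\in\{a_s,b_s\}$, this forces
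$b'_s=a_s$.
\end{proof}

\begin{lem}\label{lem:protocol}
If an $(N,t)$-scheme exists and $N^2\le n$, then
$C(\mpj_3)\le N^2+8n/t+1$.
\end{lem}
\begin{proof}
Fix in advance a partition of $[n]$ into blocks $B_a$, one for each
$a\in W$, of size at most $2n/N$ each. Put $\ell=\lceil tn/N^2\rceil$, so
that $\ell\le 2tn/N^2$.

Given $f$ and $x$, let $Y_{a,b}$ be the string of bits $x_{f(j)}$, where
$j$ runs in increasing order over those $j\in B_a$ with $f(j)\in B_b$.
Call the pair $(a,b)$ \emph{heavy} if this string is longer than $\ell$.
Otherwise call the pair \emph{light}, and pad $Y_{a,b}$ with zeros to
length $\ell$. Observe that $f$ alone determines which pairs are heavy,
and that $Y_{a,b}$ can be computed from $f$ and the bits of $x$ in $B_b$.

From now on, let $a$ and $b$ be the words with $i\in B_a$ and
$f(i)\in B_b$. The protocol is as follows.
\begin{itemize}
  \item $\plr_1$ writes an $N^2$-bit table marking the heavy pairs. Then,
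  for each tag $T$, she writes the $\ell$-bit string $Z_T$, the bitwise
  XOR of $Y_{a',b'}$ over all light pairs $(a',b')$ with tag $T$.

  \item $\plr_2$ knows $a$ and reads the table. In a fixed order, she
  writes the bits of $x$ in every block $B_c$ such that $a$ meets $c$ or
  $(a,c)$ is heavy.

  \item $\plr_3$ knows $a$, $b$ and which blocks $\plr_2$ wrote. If $(a,b)$
  is heavy, she reads $x_{f(i)}$ from $\plr_2$'s message. If it is light,
  she computes $Y_{a',b'}$ for every other light pair with tag
  $\tau(a,b)$ and XORs these strings into $Z_{\tau(a,b)}$. What remains is
  $Y_{a,b}$, from which she reads $x_{f(i)}$.
\end{itemize}

For correctness, we must check that $\plr_3$ can compute each of these
strings $Y_{a',b'}$. By~(iii), $a$ meets $b'$, so $\plr_2$ wrote the bits
of $x$ in $B_{b'}$. Together with $f$, these determine $Y_{a',b'}$.

It remains to count bits. By~(ii), $\plr_1$ writes at most
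$N^2+\ell N^2/t^2\le N^2+2n/t$ bits. At most $2n/N$ pointers leave $B_a$,
and each heavy pair $(a,c)$ accounts for more than $tn/N^2$ of them. Hence
there are at most $2N/t$ such pairs. By~(i), $\plr_2$ then writes at most
$3N/t$ blocks, or $6n/t$ bits. The answer takes one more bit.
\end{proof}

\subsection{A $k$-Player Protocol}

\begin{proof}[Proof of Theorems~\ref{thm:simple} and~\ref{thm:bc}]
Assume $n\ge2^{16}$ and take $d=\lfloor\frac12\sqrt{\log n}\rfloor$ in
Lemma~\ref{lem:scheme}. Then $N^2\le\sqrt n$ and
$t=\Omega(2^{\sqrt{\log n}/4})$, so Lemma~\ref{lem:protocol} gives
Theorem~\ref{thm:simple} for $k=3$.

For $k>3$, put $\hat x=x\circ f_{k-1}\circ\cdots\circ f_3$. The answer is
$\mpj_3(i,f_2,\hat x)$. Now $\plr_1$ knows $(f_2,\hat x)$, $\plr_2$ knows
$(i,\hat x)$ and $\plr_k$ knows $(i,f_2)$. These three can run any protocol
for $\mpj_3$ while the others stay silent. Thus
\begin{equation}\label{eq:k}
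  C(\mpj_k) ~\le~ C(\mpj_3)\,,
\end{equation}
and Theorem~\ref{thm:simple} follows.

Finally, let $\phi=\log\log n/\log n$, which lies in $(0,1)$. Then
$2^{-\sqrt{\log n}/4}=O(\phi)$, and $\phi\le(k\phi)^{(k-2)/(k-1)}$ for
every $k\ge3$. This proves Theorem~\ref{thm:bc}.
\end{proof}

\section{A Polynomial Saving}\label{sec:poly}

The alphabet in Lemma~\ref{lem:scheme} is large because agreement in even
one position has to be rare. We can use a fixed alphabet if pairs with the
same tag always differ by many swaps. Alon, Moitra and
Sudakov~\cite{AMS12} arrange this with linear codes. For our purposes a
greedy colouring is enough.

\begin{lem}\label{lem:better}
For each integer $r\ge1$, there is a $(2^{48r},\,2^r)$-scheme.
\end{lem}
\begin{proof}
Put $d=8r$, $W=[64]^d$, $N=64^d$ and $t=2^r$. Let
$V=\sum_{h\le r}\binom dh$. The binomial theorem gives
$8^{-r}V\le(1+1/8)^{8r}\le e^r$, so $V\le32^r$. Each string in $\bits^d$
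has $V-1$ others within Hamming distance $r$. We can therefore colour
$\bits^d$ greedily with $V$ colours so that distinct strings of the same
colour differ in more than $r$ positions.

Say that $a$ meets $b$ if they agree in at least $r$ positions. Let
$\sigma(a,b)\in\bits^d$ have a $1$ in position $s$ exactly when $a_s<b_s$.
The tag of $(a,b)$ consists of the sequence
$(\{a_1,b_1\},\ldots,\{a_d,b_d\})$ and the colour of $\sigma(a,b)$.

A word meets at most $\binom dr 64^{d-r}\le 32^rN/64^r=N/t$ words, which
is~(i). Since $(65/64)^8<2$, the number of tags is at most
\[
  \left(\frac{64\cdot65}{2}\right)^{8r}32^r
  ~=~ N^2\left(\frac{(65/64)^8}{8}\right)^{r}
  ~\le~ \frac{N^2}{t^2}\,,
\]
which is~(ii). For~(iii), note that the sets $\{a_s,b_s\}$ and the string
$\sigma(a,b)$ determine $(a,b)$. So if distinct pairs $(a,b)$ and $(a',b')$
have the same tag, then $\sigma(a,b)$ and $\sigma(a',b')$ are distinct
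strings of the same colour. They differ in more than $r$ positions $s$,
and in each of these $(a'_s,b'_s)=(b_s,a_s)$. Hence $a$ meets $b'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:poly}]
Assume $n\ge2^{97}$ and take $r=\lfloor(\log n)/97\rfloor$ in
Lemma~\ref{lem:better}. Then $N^2\le n^{96/97}$ and $n/t\le2n^{96/97}$.
Lemma~\ref{lem:protocol} and Eq.~\eqref{eq:k} give
$C(\mpj_k)=O(n^{96/97})$.

Each of the $\lceil\log n\rceil$ output bits of $\mpjh_k$ is an instance
of $\mpj_k$, in which $x_j$ is the corresponding bit of $f_k(j)$. Solving
these instances in parallel costs $O(n^{96/97}\log n)=O(n^{0.99})$ bits.
\end{proof}

\section{Concluding Remarks}

The complexity of $\mpj_3$ now lies between $\Omega(n^{1/2})$ and
$O(n^{96/97})$. We chose the constants in Lemma~\ref{lem:better} for ease
of checking, and the true exponent remains open.

Our protocol depends on $\plr_2$ reading the table of heavy pairs. Unlike
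the protocol of Brody and Sanchez~\cite{BS15}, it therefore does not work
as it stands with simultaneous messages. It also leaves all but three
players idle. It would be interesting to know whether the additional
players can drive the exponent to zero as $k$ grows.

\end{document}
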